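\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\dcris}{D_{\mathrm{cris}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmn}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Interpolating Eigenforms of Unbounded Slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct and classify $p$-adic analytic families of classical eigenforms of fixed level prime to $p$, without assuming that the slope is bounded. For $p\ge5$, every newform whose Galois representation is not split at $p$ lies in infinitely many such families along which the slope grows linearly with the weight. Conversely, in any family, near any member with $a_p\neq0$, the ratio of slope to weight has a limit. The limits that occur are exactly the numbers $a/(p-1+2a)$ with $a\in\Z[1/p]$ and $0\le a<1$. The families of Hida and Coleman are the case $a=0$. Both results come from a classification of analytic curves of two-dimensional local Galois representations that are crystalline in unbounded weights.
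\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Which fibres of a $p$-adic family of Galois representations are de Rham? In a bounded range of Hodge--Tate weights this is understood. Berger and Colmez \cite{bc} show that the condition is closed, and Shah \cite{shah} stratifies the base by the number of periods in that range. If the weight varies, one gets a separate condition at each integral weight, and a curve has no reason to satisfy any of them. The curves that carry families of modular forms satisfy infinitely many at once.

In dimension two and level prime to $p$, two mechanisms have been known to cause this. In the families of Hida \cite{hida} and Coleman \cite{coleman}, a crystalline period interpolates, as Kisin showed \cite{kisin}, and the slope $v_p(a_p)$ is locally constant. In families with complex multiplication by a field in which $p$ is inert, the local representations are induced and $a_p=0$. We show that there are infinitely many other kinds of families, and we determine them.

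\subsection{Related work}

The interpolation of de Rham periods is developed in \cite{kisin,bc,shah,bell}, and that of triangulations in \cite{kpx}. Berger \cite{berdih} studies the local family with $a_p=0$. The closest classification known to us is Conti's \cite{conti}. He shows that families of infinite slope are twists of finite slope families or have complex multiplication. His notion of family includes a convergent sequence of Frobenius eigenvalues. In the families constructed here, the valuations of both eigenvalues tend to infinity.

Coleman and Stein \cite{cs} study convergent sequences of eigenforms of growing slope, and Calegari and Emerton \cite{ce} discuss the closure of the modular points of fixed level. Gouv\^ea \cite{gouvea} predicted that the slopes in weight $k$, divided by $k$, equidistribute in $[0,1/(p+1)]$. Under hypotheses on the residual representation this is proved in \cite{ltxz}, by way of the ghost conjecture of Bergdall and Pollack. The same interval appears below, but we use none of these results.

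\subsection{Statement and discussion of main results}

Fix a prime $p\ge5$, an integer $N$ prime to $p$, and an embedding $\overline{\Q}\to\overline{\Q}_p$. Normalize the valuation by $v(p)=1$. Let $f$ be a newform of weight $k_0\ge2$, level $N$, and character $\psi$.

A \emph{family through $f$} is a sequence of newforms $f_k$ of level $N$ and weight $k\in k_0+M\Z_{\ge0}$, for some $M\ge1$, with $f_{k_0}=f$ and the following property. There is a closed disc containing these weights, over a finite extension of $\Q_p$, such that for every prime $\ell\nmid Np$ the function $k\mapsto a_\ell(f_k)$ extends to an analytic function on the disc that is bounded by $1$. Nothing is required of $a_p$. To \emph{restrict} a family is to replace $M$ by a multiple.

For $a\in\Z[1/p]$ with $0<a<1$, and for a positive integer $m$ with $am\in\Z$, put
\[c_m=\frac{m!\,(pm)!}{((1-a)m)!\,((p+a)m)!}.\]
This is a quotient of two binomial coefficients with top entry $(p+1)m$, so $v(c_m)=O(\log m)$.

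\begin{thmn}\label{main1}
Suppose that the Galois representation of $f$ is not a direct sum of two characters at $p$, as is automatic if $v(a_p(f))>0$. Let $a\in\Z[1/p]$ with $0<a<1$, and let $u$ be a simple root of
\begin{equation}\label{eq:quad}
X^2-a_p(f)X+(1-a)(p+a)\psi(p)p^{k_0-2}.
\end{equation}
Then there is a family through $f$ whose members of weight $k=k_0+(p-1+2a)m>k_0$ satisfy
\begin{equation}\label{eq:slope}
v(a_p(f_k))=am+v(u)+v(c_m).
\end{equation}
\end{thmn}

For a given $f$, the polynomial (\ref{eq:quad}) is separable for all but at most one $a$. For an example, take $p=5$, $f=\Delta$, and $a=1/5$. The roots of (\ref{eq:quad}) have valuations $1$ and $7$. The first root gives an analytic family of level one eigenforms through $\Delta$ whose member of weight $12+88\cdot5^i$ has slope $4\cdot5^i+2$ for all large $i$.

\begin{thmn}\label{main2}
Let $(f_k)$ be any family through a newform $f$ with $a_p(f)\ne0$. After restriction, one of the following holds.
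\begin{enumerate}[{\normalfont(a)}]
\item The associated family of Galois representations is trianguline at $p$, and $v(a_p(f_k))$ is constant for $k>k_0$.
\item Formula (\ref{eq:slope}) holds for some $a\in\Z[1/p]$ with $0<a<1$ and some root $u$ of (\ref{eq:quad}).
\end{enumerate}
For each $a$ such that (\ref{eq:quad}) is separable, at most two families of type (b) pass through $f$, up to restriction.
\end{thmn}

Any member of a family can serve as $f$, so the only families left aside are those on which $a_p$ vanishes identically. In all other cases the limit exists after restriction and satisfies
\[\lim_{k\to\infty}\frac{v(a_p(f_k))}{k}\in\left\{\frac{a}{p-1+2a}\ :\ a\in\Z[1/p],\ 0\le a<1\right\}.\]
Every element of this set occurs, at every level that carries a newform not split at $p$. Indeed, by moving far enough along one of the families of Main Theorem \ref{main1}, we can make (\ref{eq:quad}) separable for any given $a$, and Coleman's families give $a=0$. The set is dense in $[0,1/(p+1)]$ and omits the right endpoint.

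The underlying local statements are Theorems \ref{thm:exist} and \ref{thm:class}. The second needs crystalline fibres only at $k_0$ and at infinitely many of the weights $k_0+Mp^j$. We make no assumption on the residual representation. We do not treat $p=2,3$, and we give no explicit radius for the families.

\subsection{Method of proof}

A family of $(\varphi,\Gamma)$-modules near a crystalline point descends to one annulus, on which it is a connection with a single pole, and Frobenius glues the two ends. Formally along the base, this connection is a Gauss hypergeometric system. The descent uses the Tate--Sen method, as in \cite{cc,bc}. The formal description is akin to the local models of \cite{bhs}, and the $p$-adic study of this system goes back to Dwork \cite{dwork}.

The issue is convergence. The gluing involves local solutions that have a pole whenever a difference of exponents is a nonzero integer, and these integers accumulate at the base point. Along a line in the space of exponents with $a\in\Z[1/p]$ and $0<a<1$, the monodromy is trivial at each of these integers. All the poles then cancel, which gives Main Theorem \ref{main1}.

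For the converse, a comparison of the real and $p$-adic sizes of a winding number shows that the exponents of any family move along a rational line. We must then show that no change of basis makes the other lines converge. For this we adapt the infinite determinant and the notion of coexistence from the theory of Hill's equation \cite{mw}. At a resonance of order $m=p^j$, convergence forces the connection to be trivial on one end of the annulus, up to an error exponentially small in $m$. Frobenius carries this to the other end, where it contradicts an explicit product formula.

\section{Families over a single annulus}

We fix notation and then put an arbitrary family near a crystalline point into a standard form.

\subsection{Notation}

Let $E$ be a finite extension of $\Q_p$, and let $|p|=1/p$. The cyclotomic character $\chi$ has weight $-1$ and pro-$p$ part $\langle\chi\rangle$. Write $\Gamma=\Z_p^\times=\mu_{p-1}\times\Gamma_1$. To \emph{shrink} a polydisc is to decrease its radius. The \emph{slope} of a two-dimensional crystalline representation is the valuation of the trace of $\varphi$ on $\dcris$.

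Let $D(V)$ denote the $(\varphi,\Gamma)$-module over the Robba ring $\cR$ attached to a family $V$ of representations of $G_{\Q_p}$ \cite{bc,kl}. This functor commutes with base change and is fully faithful over Artinian bases. We use the following results.
\begin{enumerate}[(F1)]
\item A family of $(\varphi,\Gamma)$-modules over an affinoid that is \'etale at a point has the form $D(V)$ on a neighborhood of that point \cite[Theorem 0.2]{kl}.
\item We have $\dcris(V)=D(V)[1/t]^\Gamma$. If $V$ is crystalline, then $D(V)$ is obtained from $\cR\otimes\dcris(V)$ by modifying it at the points $\zeta_{p^n}-1$ according to the filtration $\varphi^n(\mathrm{Fil})$ \cite{ber02,ber08}.
\item A system of convergent analytic equations over $E$ that has a formal solution has a convergent solution with the same constant term \cite{artin}.
\end{enumerate}

Let $\pi$ be the usual variable, so that $t=\log(1+\pi)$. Let $x\in\pi+\pi^2\Z_p[[\pi]]$ be the Lubin--Tate coordinate with $\varphi(x)=px+x^p$, on which $\mu_{p-1}$ acts linearly. Put $z=-x^{p-1}/p$, $\theta=z\,d/dz$, and $q=p^{p-1}$. Then
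\[\varphi(z)=qz(1-z)^{p-1},\qquad t=x\prod_{n\ge0}(1-\varphi^n(z)).\]
Define
\[P_+=\{p^{1/4}\le|z|\le p^{1/3}\},\qquad P_-=\varphi(P_+)=\{|q|p^{p/4}\le|z|\le|q|p^{p/3}\},\]
and let $P$ be the smallest annulus containing both. Because $p\ge5$,
\begin{equation}\label{eq:radii}
|x|>1/p\ \text{ on }P,\qquad |z|^2<|q|\ \text{ on }P_-.
\end{equation}
We allow ourselves to move $1/4$ and $1/3$ slightly toward each other, so that functions on the interior $P^\circ$ become functions on $P$. The only zero of $t$ on $P$ is $z=1$. The operator $\nabla=t\,d/dt$ equals $(1-z)\eta\theta$ there, where $\eta$ is a unit of norm $1$.

\subsection{Models}

A \emph{model} of a $(\varphi,\Gamma)$-module is an extension of it inward to the inner radius of $P$. After taking $\mu_{p-1}$-invariants, a model is the same as a $\Gamma_1$-equivariant vector bundle $D$ on $P$ with an equivariant isomorphism $\varphi^*(D|_{P_-})\cong D|_{P_+}$. One recovers the rest by gluing the pullbacks under powers of $\varphi$. By (F2), a crystalline representation has a model, which equals $\cO\otimes\dcris$ away from the zeros of $t$.

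\begin{lem}\label{lem:model}
Let $V$ be a family over a disc with coordinate $\epsilon$, with $V_0$ crystalline. After shrinking, $D(V)$ has a model whose fibre at $0$ is the model $D_0$ just described.
\end{lem}

\begin{proof}
Let $r$ be the inner radius of $P$ in the coordinate $x$, and put $r_n=r^{1/p^n}$. The function $t$ has no zero on the circles $|x|=r_n$. For large $n$, the family $D$ is defined on $|x|\ge r_{n+1}$ and has fibre $D_0$. It suffices to extend such a family over $I=\{r_n\le|x|\le r_{n+1}\}$, for any $n\ge0$.

Put $I'=\varphi^{-1}(I)$ and $\mathcal E=\End(D_0|_I)$. Then
\[\End(D_0|_{I'})=\varphi(\mathcal E)\oplus\mathcal E^\perp,\qquad \mathcal E^\perp=\bigoplus_{i=1}^{p-1}(1+\pi)^i\varphi(\mathcal E).\]
Let $\gamma=1+p$. On the $i$th summand, $\gamma-1$ corresponds to the operator $((1+\pi)^i-1)\gamma+(\gamma-1)$ on $\mathcal E$. On a boundary circle of $I$, of radius $\rho$, the operator $\gamma-1$ has norm at most $\max(1/p,\rho^{p-1})$. By (\ref{eq:radii}) this is less than $\rho=|(1+\pi)^i-1|$. The Neumann series for the inverse therefore converges on both boundary circles, hence on $I$. So $\gamma-1$ is invertible on $\mathcal E^\perp$.

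After shrinking, identify $D|_{I'}$ with the constant family $D_0|_{I'}$. Then $\gamma$ acts by $U\gamma$ with $U\equiv1\pmod\epsilon$. After shrinking again, the contraction principle solves $U\gamma(1+X)=(1+X)U'$ with $X$ in $\mathcal E^\perp$ and $U'-1$ in $\varphi(\mathcal E)$, both divisible by $\epsilon$. Thus $(1+X)\varphi(D_0|_I)$ is a $\gamma$-stable descent of $D|_{I'}$ along $\varphi$.

Such a descent is unique, and the same holds over each boundary circle. Indeed, if $g\equiv1\pmod\epsilon$ relates two of them, the lowest term in $\epsilon$ of the $\mathcal E^\perp$-component of $g$ is killed by $\gamma-1$, so this component is zero. It follows that the descent is $\Gamma$-stable. It also follows that on the outer circle it agrees with the descent given by Frobenius. We may therefore glue it to $D$.
\end{proof}

Fix $h\ge1$. Let $\cN$ be a rank two bundle on $P$, over some base, with a connection that has a logarithmic pole at $z=1$. Suppose that the eigenvalues of the residue are close to $0$. Let $L\subset\cN/(z-1)$ be a rank one summand stable under the residue. It lifts uniquely to a $\nabla$-stable rank one summand $\widetilde L$ of $\cN/(z-1)^h$, because the equation at order $n$, for $0<n<h$, has a coefficient close to $n$. We write
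\[\cN(L)=\cN+(z-1)^{-h}\widetilde L.\]

\begin{prop}\label{prop:form}
Let $V$ be a rank two family over a disc with coordinate $\epsilon$, with Sen weights $0$ and $h+\epsilon$. Suppose that $V_0$ is crystalline with Frobenius $\Phi_0$. After shrinking, we have the following.
\begin{enumerate}[{\normalfont(a)}]
\item The model of $D(V)$ is $\cN(L)$, where $\cN$ is free, $\nabla=(1-z)\eta(\theta+A)$, and Frobenius is $Y\mapsto\Psi\varphi(Y)$. The matrix $(z-1)A$ is analytic on $P$, and $A\equiv0$ and $\Psi\equiv\Phi_0$ modulo $\epsilon$. The residue at $z=1$ has eigenvalues $0$ and $-\epsilon$, and it acts on $L$ by $-\epsilon$.
\item After a formal change of basis in $1+\epsilon M_2(\cO(P^\circ))[[\epsilon]]$, we have
\begin{equation}\label{eq:normal}
A=A_0+A_1\frac z{z-1},\qquad \Psi=F^\infty\,\Phi\,(1-z^{-1})^{(p-1)A_0}\,\varphi(F^0)^{-1},
\end{equation}
where $A_0,A_1,\Phi$ have entries in $E[[\epsilon]]$ and $A_0+A_1=p\Phi A_0\Phi^{-1}$. Here $F^0=1+O(z)$ and $F^\infty=1+O(z^{-1})$ are determined by
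\[(\theta+A)F^0=F^0A_0,\qquad(\theta+A)F^\infty=F^\infty(A_0+A_1).\]
\item Modulo any power of $\epsilon$, each $\gamma\in\Gamma_1$ acts on the model by $\exp(\log\chi(\gamma)\nabla)$.
\end{enumerate}
\end{prop}

\begin{proof}
On the model $D$ of Lemma \ref{lem:model}, the residue has eigenvalues $0$ and $-h-\epsilon$. The eigenline for $0$ lifts uniquely to a stable summand of $D/(z-1)^h$, since $n-h-\epsilon$ is a unit for $0\le n<h$. Let $\cN\subset D$ be the preimage of this summand, and let $L$ be the image of $(z-1)^hD$ in $\cN/(z-1)$. Then $D=\cN(L)$. At $\epsilon=0$ we have $\cN=\cO\otimes\dcris(V_0)$. Lifting a basis of $\dcris(V_0)$ gives (a).

Every function on $P^\circ$ with at most a simple pole at $1$ has the form $c+c'z/(z-1)+\theta g$ with $g\in\cO(P^\circ)$. Induction on the power of $\epsilon$ gives the first formula of (\ref{eq:normal}). The coefficients in $\epsilon$ of $F^0$ and $F^\infty$ are iterated integrals, which converge for $|z|<1$ and $|z|>1$ respectively. That Frobenius is horizontal says precisely that
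\[X=(F^\infty)^{-1}\Psi\,\varphi(F^0)(1-z^{-1})^{-(p-1)A_0}\]
satisfies $\theta X+(A_0+A_1)X=pXA_0$. As $A_0$ and $A_1$ are divisible by $\epsilon$, the matrix $X$ is constant in $z$. This proves (b).

Modulo $\epsilon^n$, the spectral norm of $\gamma-1$ is at most its norm on $\cO(P)$, which is at most $p^{-2/3}<p^{-1/(p-1)}$. So $\gamma=\exp\log\gamma$, which is (c).
\end{proof}

\section{Construction of the families}

We now run Proposition \ref{prop:form} backward, choosing the exponents so that (\ref{eq:normal}) converges.

\subsection{A product formula}\label{sec:product}

Let $\Pi$ be a rank one idempotent on a plane, with $\Pi e_0=0$ and $\Pi e_1=e_1$. Let $C$ be an endomorphism with an eigenvalue $c$, and let $\mu_1,\mu_2$ be the eigenvalues of $\Pi+C-c$. Consider
\begin{equation}\label{eq:L0}
\cL^0_\sigma=y\frac d{dy}+\sigma\left(\Pi+C\frac y{y-1}\right).
\end{equation}
Suppose that $\sigma=\mp m$ for an integer $m\ge1$. We call $e_0$ and $e_1y^{\pm m}$ the \emph{resonant monomials}. We write $\mathbf e_-$ for the one of lower degree and $\mathbf e_+$ for the other. Let $C'$ be the off-diagonal entry of $C$ that leads from the line of $\mathbf e_-$ to the line of $\mathbf e_+$.

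There is a unique $Y=\mathbf e_-+(\text{terms of intermediate degree})$ such that $\cL^0_\sigma Y$ has no term of degree below that of $\mathbf e_+$. Let $\Omega$ be the coefficient of $\mathbf e_+$ in $\cL^0_\sigma Y$. It vanishes exactly when $\cL^0_\sigma$ has a basis of solutions in formal Laurent series.

\begin{lem}\label{lem:omega}
Up to sign, $\displaystyle\Omega=mC'\prod_{n=1}^{m-1}\frac{(n-\mu_1m)(n-\mu_2m)}{n(n-m)}$.
\end{lem}

\begin{proof}
Multiplying $Y$ by a power of $1-y$, we may assume that $c=0$, so that $C$ has rank at most one. Suppose that $\sigma=-m$, and put $U_n=(n+\sigma\Pi)Y_n$. The equation for the coefficients $Y_n$ is $U_{n+1}=U_n+\sigma CY_n$. Thus $U_1=\sigma Ce_0$, each $U_n$ lies in the image of $C$, and
\begin{equation}\label{eq:rec}
U_{n+1}=\frac{\det(n+\sigma(\Pi+C))}{\det(n+\sigma\Pi)}\,U_n
\end{equation}
for $0<n<m$. The $e_1$-coordinate of the resulting $U_m$ is $-\Omega$. The case $\sigma=m$ reduces to this one on replacing $(\Pi,C)$ by $(1-\Pi,-C)$. This replaces $\mu_i$ by $1-\mu_i$ and leaves the product unchanged.
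\end{proof}

For a rational number $a>-(p-1)/2$, put
\[\kappa=p-1+2a,\qquad\tau=(1-a)(p+a)/p.\]
Let $\Pi,\Pi'$ be rank one idempotents, and put
\[B_1=p\Pi'-\Pi,\qquad B=\Pi+B_1\frac z{z-1}.\]
Since $\det B_1=p(\tr\Pi\Pi'-1)$, the eigenvalues of $B_1$ are $-a$ and $p-1+a$ if and only if $\tr\Pi\Pi'=\tau$. Assume this. If $\Pi$ and $\Pi'$ have a common eigenline, then $\tau\in\{0,1\}$, so $a\in\{0,1\}$. At each of its three singular points, the connection $\theta+sB$ takes the form (\ref{eq:L0}), with the following data.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c}
y&\sigma&\text{idempotent}&C&\mu_1,\ \mu_2\\\hline
z&s&\Pi&B_1&a,\ \ p+a\\
1/z&-ps&\Pi'&-B_1/p&-a/p,\ \ (1-a)/p\\
1-z&\kappa s&(B_1+a)/\kappa&\Pi/\kappa&a/\kappa,\ \ (p+a)/\kappa
\end{array}
\end{equation}
In the last row we have added the scalar $as$ to the operator.

\subsection{Cancellation of poles}

For the rest of this section, $a\in\Z[1/p]$ and $0<a<1$. For $u=(u_0,u_1)\in\mathbf G_m^2$, put
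\[\Pi=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad\Phi(u)=\begin{pmatrix}u_0&1\\(1-\tau^{-1})u_0u_1&u_1\end{pmatrix},\qquad\Pi'=\Phi\Pi\Phi^{-1}.\]
Then $\det\Phi=u_0u_1/\tau$ and $\tr\Pi\Pi'=\Phi_{00}\Phi_{11}/\det\Phi=\tau$. Let $L(u)$ be the eigenline of $B_1$ for $-a$. Let $F^0$ and $F^\infty$ be the series of Proposition \ref{prop:form}(b) for $A=sB$. Fix a point $u^\circ$, and let $(s,u)$ range over a small polydisc around $(0,u^\circ)$.

\begin{lem}\label{lem:converge}
Let $r<1$. After shrinking, $F^0$ is analytic for $|z|\le r$ and $F^\infty$ is analytic for $|z|\ge1/r$. Both differ from $1$ by matrices of norm less than $1$.
\end{lem}

\begin{proof}
In the notation of the first two rows of (\ref{eq:table}), either series is $\sum F_ny^n$ with $F_0=1$ and
\[(n+\sigma\ad\Pi)F_n=\sigma C(F_0+\dots+F_{n-1}).\]
Solving for $F_n$ divides the entries of the right side by $n$ or $n\pm\sigma$. In both rows, some $\mu_i$ lies in $\Z[1/p]\cap(0,1)$. If $\rho$ is small, then for every positive integer $n$ with $|n|\le\rho$ the number $\mu_in$ is an integer in $[1,n-1]$. Lemma \ref{lem:omega} then shows that the equation for $F_n$ is solvable at $\sigma=\mp n$, for every $u$. The earlier coefficients are uniquely determined there, so the relevant entry of the right side is divisible by $n\pm\sigma$. By induction, every $F_n$ is analytic for $|\sigma|\le\rho$.

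The Gauss norm on the polydisc is multiplicative, and $|n\pm\sigma|\ge|n|$ in that norm. So if $\rho|C|\le p^{-l}$ with $l\ge0$ an integer, then
\[|F_n|\le\prod_{i=1}^n\max(1,p^{-l}/|i|)\le p^{\,np^{-l}/(p-1)}.\]
Taking $l$ large gives convergence. The last assertion follows by shrinking again, since $F=1$ at $s=0$.
\end{proof}

\subsection{Crystalline fibres and their slopes}

Let $W(u)$ be the filtered $\varphi$-module with Frobenius $\Phi(u)$, jumps $0$ and $h$, and $\mathrm{Fil}^h=L(u)$.

\begin{thm}\label{thm:exist}
Suppose that $W(u^\circ)$ is weakly admissible. There is a family $\cV$ of representations of $G_{\Q_p}$ on a polydisc around $(0,u^\circ)$, with Sen weights $0$ and $h+\kappa s$, that has the following properties.
\begin{enumerate}[{\normalfont(a)}]
\item At every Artinian point with $s=0$, it is crystalline with $\dcris\cong W(u)$.
\item For every integer $m$ in the disc with $am\in(p-1)\Z$, the fibre $\cV_{m,u}$ is crystalline.
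\item If moreover $m$ is positive and large, this fibre has slope $am+v(u_1)+v(c_m)$.
\end{enumerate}
\end{thm}

\begin{proof}
Give $\cN=\cO^2$ the operator $\nabla=(1-z)\eta(\theta+sB)$. For small $s$ it has norm at most $p^{1/3}$, so $\exp(\log\chi(\gamma)\nabla)$ defines a semilinear action of $\Gamma_1$. This action preserves $\cN(L(u))$. By Lemma \ref{lem:converge}, formula (\ref{eq:normal}) defines an invertible analytic matrix $\Psi$ on $P_+$. The map $Y\mapsto\Psi\varphi(Y)$ commutes with $\nabla$, and therefore with $\Gamma_1$.

So $\cN(L(u))$ is a model of a family $D$ of $(\varphi,\Gamma)$-modules, with Sen weights $-(p-1+a)s$ and $h+as$. Over $s=0$ it is the module that (F2) attaches to $W(u)$. By (F1), the twist of $D$ by $\langle\chi\rangle^{-(p-1+a)s}$ comes from a family $\cV$ near $(0,u^\circ)$, and (a) holds.

Let $s=m$. The matrices $Y^0=F^0z^{-m\Pi}$ and $Y^\infty=F^\infty\Phi z^{-pm\Pi}$ are fundamental solutions of $\theta+mB$. Viewed over the complex numbers, this Fuchsian system has trivial monodromy at $0$ and $\infty$, hence trivial monodromy. Its solutions are therefore rational functions, and $Y^\infty=Y^0K$ for a constant matrix $K$. Formula (\ref{eq:normal}) gives
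\[\Psi\varphi(Y^0)=Y^0Kq^{-m\Pi}.\]
The columns of $Y^0$ are killed by $\nabla$, so they are fixed by $\Gamma_1$. They thus give a basis of $D[1/t]^\Gamma$, on which Frobenius is $Kq^{-m\Pi}$. Since $(p-1+a)m$ is divisible by $p-1$, our twist is by a power of $\chi$. This proves (b), and shows that the trace of Frobenius on $\dcris(\cV_{m,u})$ is
\begin{equation}\label{eq:trace}
p^{am}(K_{11}+q^mK_{00}).
\end{equation}

Now let $m>0$. We have $\det Y^0=z^{-m}(1-z)^{-(p-1)m}$, from which $\det K=\det\Phi$. To compute $K_{11}$, write $Y^0e_0=(1-z)^{am}\sum_{n\ge0}Q(n)z^n$ and put $\xi=(B_1+a)e_0\neq0$. By (\ref{eq:rec}), for $n\ge1$ we have
\[Q(n)=m\frac{g(n)}{g(1)}(n+m\Pi)^{-1}\xi,\qquad g(n)=\prod_{0\le i<am}(n+i)\prod_{m\le i<(p+a)m}(n+i).\]
The right side is a polynomial in $n$. Its value at $0$ lies in $\ker\Pi$ and, by the recursion, is sent to $\xi$ by $B_1+a$. So this value is $e_0=Q(0)$.

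The expansion of $\sum_{n\ge0}Q(n)z^n$ at infinity is therefore $-\sum_{n<0}Q(n)z^n$, whose first nonzero term has $n=-am$. We have $g(-am)/g(1)=\pm(1-a)c_m/p$. Hence the value of $Y^0e_0$ at infinity has $e_1$-coordinate
\[\pm c_m\Pi'_{10}=\pm c_mu_1\Phi_{10}/\det\Phi.\]
On the other hand, $Y^0=Y^\infty K^{-1}$ shows that this value is $(K_{11}/\det K)\Phi e_0$. As $\Phi_{10}\ne0$, we get
\[K_{11}=\pm u_1c_m.\]

It remains to bound $K_{00}$. Apply Lemma \ref{lem:converge} with $r^{-2(p+1)}\le p$. The local exponents show that $(1-z)^{(p-1+a)m}F^0$ is a polynomial in $z$ of degree at most $(p+1)m$. Likewise $(1-z^{-1})^{(p-1+a)m}F^\infty$ is a polynomial in $z^{-1}$ of degree at most $(p+1)m$. So $F^0$ and $F^\infty$ have Gauss norm at most $p^{m/2}$ on $|z|=1$. Since $\det Y^0$ has Gauss norm $1$, we obtain $|K|\le|\Phi|p^m$. For large $m$ the term $K_{11}$ dominates in (\ref{eq:trace}), and (c) follows.
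\end{proof}

\section{Classification}

This section proves the following converse.

\begin{thm}\label{thm:class}
Let $V$ be as in Proposition \ref{prop:form}, with $\tr\Phi_0\neq0$. Suppose that, for some integer $M\ge1$, the fibre $V_\epsilon$ is crystalline at $\epsilon=Mp^j$ for infinitely many $j$. After shrinking, one of the following holds.
\begin{enumerate}[{\normalfont(a)}]
\item There is an analytic family of characters $\delta_\epsilon$ of $\Q_p^\times$ with nonzero maps $\cR(\delta_\epsilon)\to D(V_\epsilon)$. The crystalline fibres at large positive integers $\epsilon$ all have the same slope.
\item There are $a\in\Z[1/p]\cap(0,1)$ and an analytic function $u(s)$ such that $V_{\kappa s}$ has the same trace as $\cV_{s,u(s)}$, where $\cV$ is the family of Theorem \ref{thm:exist}.
\end{enumerate}
\end{thm}

For a Laurent series $Y=\sum Y_ny^n$ we write $|Y|_r=\sup_n|Y_n|r^n$.

\subsection{Linearity of the exponents}

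\begin{lem}\label{lem:linear}
Under the hypotheses of Theorem \ref{thm:class}, the eigenvalues of $A_0$ are $\lambda\epsilon$ and $\lambda'\epsilon$ for two distinct rational numbers $\lambda,\lambda'$.
\end{lem}

\begin{proof}
Let $\epsilon=Mp^j$ be one of the given points, with $j$ large. The weights are nonnegative, so $\dcris(V_\epsilon)\subset D(V_\epsilon)$ by (F2). Its elements extend to sections of the model, as one sees by applying the usual left inverse of $\varphi$ repeatedly. After extending scalars, choose an eigenvector $Y$ of Frobenius. Then $(z-1)^hY$ is analytic on $P$, and
\[(\theta+A)Y=0,\qquad\Psi\varphi(Y)=\alpha Y,\qquad0\le v(\alpha)\le h+Mp^j.\]

The real function $\beta(\rho)=\log|(z-1)^hY|_{e^\rho}$ is convex. When $e^\rho$ is a radius of $P_+$, it satisfies
\[\beta(\rho)=\beta(p\rho+\log|q|)+v(\alpha)\log p+O(1).\]
The chord between these two arguments has slope $O(p^j)$. So the derivative of $\beta$ is bounded above on $P_-$, and below on $P_+$, by a constant multiple of $p^j$. The displayed relation transfers the lower bound to chords in $P_-$. Fix a radius $r\notin p^{\Q}$ in the interior of $P_-$. We conclude that $w=\beta'(\log r)$ is $O(p^j)$ as a real number. This integer $w$ is the degree of the unique dominant term of $Y$ at radius $r$.

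For any $n\ge2$, truncating the formal changes of basis gives an analytic one after which $A\equiv A_0\pmod{\epsilon^n}$ near radius $r$. For large $j$ it does not change $w$. Let $\xi z^w$ be the new dominant term, and let $A_0^{(n)}$ be the truncation of $A_0$. The coefficient of $z^w$ in the differential equation gives
\[|(w+A_0^{(n)})\xi|\le C_n|\epsilon|^n|\xi|,\]
with $C_n$ independent of $j$. In particular $w/\epsilon$ is bounded $p$-adically. It is also bounded as a real number, so it takes finitely many values. We may therefore assume that $w=-\lambda\epsilon$ for a fixed $\lambda\in\Q$. Then $\det(A_0-\lambda\epsilon)$ vanishes to every order, so $\lambda\epsilon$ is an eigenvalue of $A_0$. The other eigenvalue is a rational multiple $\lambda'\epsilon$, because $(p-1)\tr A_0=\tr A_1=-\epsilon$.

Suppose that $\lambda=\lambda'$. Then $A_0\equiv(\lambda+\nu)\epsilon\pmod{\epsilon^2}$ with $\nu$ nilpotent. We have $\nu\ne0$, since $A_1=p\Phi A_0\Phi^{-1}-A_0$ is not scalar to first order. Repeat the argument in a basis with $\nu e_1=e_0$, and take $n=2$. The inequality above shows that the $e_0$-coordinate $y_0$ of $Y$ has dominant degree $w=-\lambda\epsilon$.

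The constant term of $\tr A$ on $P_-$ has Taylor series $\tr A_0$ in $\epsilon$, so it equals $-2w$. The other terms of $\tr A$ are small. Hence the Wronskian $\omega$ of $Y$ with a second solution $Y'$ has dominant degree $2w$. If $y_0'$ is the $e_0$-coordinate of $Y'$, then
\[\theta(y_0'/y_0)=-A_{01}\omega/y_0^2,\qquad A_{01}\equiv\epsilon\pmod{\epsilon^2}.\]
The right side of the first equation has dominant degree $0$, while the left side has no constant term. This is a contradiction.
\end{proof}

\subsection{Perturbing a resonance}

Keep the notation of (\ref{eq:L0}), and consider
\begin{equation}\label{eq:L}
\cL_\sigma=\cL^0_\sigma+\sigma^2R(\sigma,y).
\end{equation}
Here $R$ is a matrix of Laurent series whose coefficients are analytic in $\sigma$ on a disc around $0$. We assume that $|R|_r$ is bounded uniformly in $\sigma$ and in $r\in[r_0,1]$, for some $r_0<1$. For a power $T$ of $p$, let $\cH_T$ be the span of the monomials $e_iy^n$ with $-T<n<T$. Let $\cL_{\sigma,T}$ be the operator $\cL_\sigma$ on $\cH_T$, followed by truncation to $\cH_T$.

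Fix a sign and integers $M,l$ with $p^l>M\ge1$. Put $m=Mp^j$ and $T=p^{j+l}$, and let $U$ be the disc $|\sigma\pm m|\le|m|^{3/2}$. We take $j$ large. From now on, $X=O(c)$ means that the $p$-adic norm of $X$ is at most a constant times the real number $c$, where the constant does not depend on $j$, $\sigma$, or $r$. Note that $|m|$ is comparable to $1/m$.

We call the resonance \emph{obstructed} if $C'\ne0$, the $\mu_i$ are rational, and no $\mu_im$ is an integer in $[1,m-1]$ for any $j$.

Split $\cH_T$ into the span of the two resonant monomials and the span of the others. Let $S(\sigma)$ be the Schur complement of the nonresonant block of $\cL_{\sigma,T}$. Thus $SY'=\cL_{\sigma,T}Y$, where $Y$ has resonant part $Y'$ and is chosen so that $\cL_{\sigma,T}Y$ is resonant. Write $S_0$ and $S_1$ for the diagonal entries of $S$ at $e_0$ and $e_1y^{\pm m}$. Write $b_+$ for the entry from $\mathbf e_-$ to $\mathbf e_+$, and $b_-$ for the remaining entry.

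\begin{lem}\label{lem:schur}
For $\sigma\in U$ and $r\in[r_0,1]$ we have the following.
\begin{enumerate}[{\normalfont(a)}]
\item The nonresonant block has an inverse of norm $O(|m|^{-1})$ for $|\cdot|_r$. Its determinant has the same absolute value as the product of the corresponding diagonal entries of $\cL^0_\sigma$.
\item We have
\[S_0=O(|m|^2),\quad S_1=\sigma\pm m+O(|m|^2),\quad b_+=\Omega+O(|m|^{3/2}),\quad b_-=O(|m|^2r_0^m).\]
\item If the resonance is obstructed, then $|b_+|$ is comparable to $|m|$, and there is no plane in $\cH_T$ on which $|\cL_{\sigma,T}Y|_r\le|m|^2r^m|Y|_r$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $\cL^0_\sigma$ is the sum of a diagonal operator and one that strictly raises the degree. Its nonresonant diagonal entries $n$ and $n+\sigma$ have absolute value at least $|T|$, and only boundedly many are smaller than $|\sigma||C|$. Each entry of the inverse of its nonresonant block is a sum over chains of monomials of increasing degree. A chain contributes one inverse diagonal entry, times factors of size at most $|\sigma||C|/|d|$ for distinct diagonal entries $d$. So the entry is $O(|m|^{-1})$. This inverse does not lower degrees, so its norm is $O(|m|^{-1})$ for every $r\le1$. The perturbation $\sigma^2R$ has norm $O(|m|^2)$, and (a) follows.

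All blocks that involve a resonant monomial are $O(|m|)$. So a perturbation of norm $\delta\le|m|^{3/2}$ changes $S$ by $O(\delta)$. For $\cL^0_\sigma$, triangularity gives $S_0=b_-=0$ and $S_1=\sigma\pm m$. It also gives $b_+=\Omega$ when $\sigma=\mp m$. Part (b) follows by using $r=1$ for $b_+$ and $r=r_0$ for $b_-$.

Suppose that the resonance is obstructed. By Lemma \ref{lem:omega},
\[|\Omega|=|mC'|\prod_{i=1}^2\prod_{n=1}^{m-1}|1-\mu_im/n|.\]
A factor differs from $1$ only if $|n|\le|\mu_im|$, which puts $n/m$ in a finite set independent of $j$. No factor vanishes. So $|\Omega|$ and $|b_+|$ are comparable to $|m|$.

Suppose that a plane as in (c) exists. For $Y$ in this plane with resonant part $Y'$, part (a) gives $|Y|_r\le C_0|Y'|_r$ and $|SY'|_r\le C_0|\cL_{\sigma,T}Y|_r$ for a constant $C_0$. The first bound lets us choose $Y$ with $Y'=\mathbf e_-$. The second then gives $b_+=O(|m|^2)$, a contradiction.
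\end{proof}

The next result converts formal information at $\sigma=0$ into an estimate at a resonance.

\begin{prop}\label{prop:hill}
Let $M=1$, and suppose that the resonance is obstructed. Suppose that $\cL_\sigma$ kills a formal power series in $\sigma$ that has constant term $e_0$ and whose coefficients are analytic on $r_0<|y|<1$. Let $I\subset(r_0,1)$ be compact, and let $l$ be large. Then for all large $j$ there are a point $\sigma=\mp m+O(|m|^2)$ and a plane in $\cH_T$ on which
\[|\cL_\sigma Y|_r\le r^m|Y|_r\qquad\text{for all }r\in I.\]
\end{prop}

\begin{proof}
Put $\varrho=r_0^{1/2}$. We first let $T$ be any large power of $p$ and take $0<|\sigma|\le|T|$. The proof of Lemma \ref{lem:schur}(a) applies to the block of all monomials other than $e_0$, and shows that its inverse is $O(|\sigma|^{-1})$, uniformly in $T$. So there are a unique $Y_T\in\cH_T$ with $e_0$-coefficient $1$ and a scalar $\Lambda_T(\sigma)$ such that
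\[\cL_{\sigma,T}Y_T=\Lambda_Te_0.\]
Both are $O(1)$ for all $r\in[r_0,1]$. In particular $\Lambda_T$ is analytic on $|\sigma|\le|T|$. The same bound on the inverse shows that
\begin{equation}\label{eq:stable}
\Lambda_T-\Lambda=O(|\cL_{\sigma,T}Y-\Lambda e_0|_\varrho)
\end{equation}
for any scalar $\Lambda$ and any $Y\in\cH_T$ with $e_0$-coefficient $1$.

Since $Y_{pT}$ is bounded at the radii $r_0$ and $1$, its terms outside $\cH_T$ are $O(\varrho^T)$ at radius $\varrho$. So (\ref{eq:stable}) gives
\[\Lambda_T-\Lambda_{pT}=O(\varrho^T)\qquad\text{for }|\sigma|\le|pT|.\]
Now normalize the formal solution to have $e_0$-coefficient $1$, truncate it modulo $\sigma^{n+1}$ and then to $\cH_T$, and apply (\ref{eq:stable}). For fixed $n$ this gives $\Lambda_T=O(|T|^{n+1})$ on $|\sigma|\le|T|$. Hence the coefficient $\lambda_{T,n}$ of $\sigma^n$ in $\Lambda_T$ tends to $0$ as $T\to\infty$.

Telescoping and using Cauchy's inequality, we get two bounds that are uniform in $n$:
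\[\lambda_{T,n}(pT)^n=O\Big(\max_{i\ge0}\varrho^{p^iT}p^{in}\Big),\qquad\lambda_{T,n}(pT)^n=O(p^{-n}).\]
If $p^{-n}\ge\varrho^T$, the first is $O(\varrho^T)$. Otherwise the second is. Therefore
\begin{equation}\label{eq:small}
\Lambda_T=O(\varrho^T)\qquad\text{for }|\sigma|\le|pT|.
\end{equation}

Return to $T=p^lm$, and consider the analytic function
\[\Delta(\sigma)=\det\cL_{\sigma,T}\Big/\Big(m\prod_{0<n<T}n^4\Big).\]
The bounds for the block of monomials other than $e_0$ also hold when $|\sigma|=p|m|$ and $\sigma$ lies in no residue class of that circle containing an integer. At such points, and for $0<|\sigma|\le|pT|$, we have
\[|\Delta|=|\Lambda_T|\,|\sigma/m|\prod_{0<n<T}|1-\sigma^2/n^2|,\]
which is at most a constant times $|\Lambda_T|$. So $\Delta=O(1)$ on the disc $|\sigma|\le p|m|$. By (\ref{eq:small}), $\Delta=O(\varrho^T)$ on the disc $|\sigma|\le p^{-l-1}|m|$. The logarithm of the supremum norm is convex in the logarithm of the radius. Hence, for $l\ge2$,
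\[\Delta=O(\varrho^{T/(l+2)})=O(r_0^{3m})\qquad\text{on }|\sigma|\le|m|.\]
On $U$, Lemma \ref{lem:schur}(a) shows that $|\Delta|$ is comparable to $|\det S|/|m|$. Thus
\[S_0S_1-b_+b_-=O(r_0^{3m})\qquad\text{on }U.\]

By Lemma \ref{lem:schur}(b), the function $S_1$ has a zero $\sigma=\mp m+O(|m|^2)$, and its derivative there is a unit. As $|b_+|$ is comparable to $|m|$, we get $|b_-|\le r_0^{2m}$ at this point. Moreover $S_0S_1=O(|m|^3r_0^m)$ throughout $U$. Differentiating at our point and using Cauchy's inequality gives $|S_0|\le r_0^m$. So $S$ has norm at most $r^m$ for every $r\in[r_0,1]$.

Take the plane of all $Y\in\cH_T$ for which $\cL_{\sigma,T}Y$ is resonant. The desired inequality holds on it with $\cL_{\sigma,T}$ in place of $\cL_\sigma$. The plane has a basis $Y_\pm$ with resonant parts $\mathbf e_\pm$, and $Y_\pm=O(|\mathbf e_\pm|_r)$ at both $r=r_0$ and $r=1$. So the terms of $\cL_\sigma Y_\pm$ outside $\cH_T$ are
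\[O\big(\max(r,r_0/r)^{T-m}|\mathbf e_\pm|_r\big)\]
at radius $r$. For $r\in I$ and large $l$ this is less than $r^m|\mathbf e_\pm|_r$. The norm of any $Y$ is at least that of its resonant part, so the inequality holds for $\cL_\sigma$ as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

Twisting $V$ by $\langle\chi\rangle^\mu$ adds $\mu\,\theta t/t$ to $A$. It therefore adds $\mu/(p-1)$ to $A_0$ and $\mu$ to $A_1$. Order the numbers of Lemma \ref{lem:linear} so that $\lambda<\lambda'$. Define
\[\kappa=(\lambda'-\lambda)^{-1}=p-1+2a,\qquad s=\epsilon/\kappa,\]
so that $a$ is rational and $a>-(p-1)/2$. After twisting by $\langle\chi\rangle^{(p-1+a)s}$, the eigenvalues of $A_0$ are $0$ and $s$. Those of $A_1$ are $(p-1+a)s$ and $-as$, and the latter is the eigenvalue on $L$. After a further change of basis over $E[[s]]$ we have
\[A_0=s\Pi,\qquad\tr(\Pi\Phi\Pi\Phi^{-1})=\tau,\]
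with $\Pi=\operatorname{diag}(0,1)$.

Let $\Pi'$ and $B$ be formed from the value of $\Phi$ at $s=0$. Truncating the formal change of basis gives an analytic one after which $A=sB+s^2R$, with $(z-1)R$ analytic on $P$. So for each row of (\ref{eq:table}) the connection has the form (\ref{eq:L}).

\smallskip\noindent\emph{Step 1. We have $a\ge0$.}
Suppose that $a<0$, and use the last row of (\ref{eq:table}) at a crystalline point $\sigma=\epsilon=Mp^j$. The resonance is obstructed, because $\Pi$ and $\Pi'$ have no common eigenline and $\mu_1<0<1<\mu_2$. The fibre is crystalline, and the scalars that we have added to the connection have integral total residue $\epsilon$ at $y=0$. So $\cL_\sigma$ kills a plane of formal Laurent series in $y=1-z$, whose nonzero elements have order $0$ or $-\epsilon$. Here $R$ has no negative powers of $y$. The truncations of these series therefore form a plane killed by $\cL_{\sigma,T}$. This contradicts Lemma \ref{lem:schur}(c).

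\smallskip\noindent\emph{Step 2. If $a>0$, then $a\in\Z[1/p]$ and $a<1$.}
Suppose not, and let $m=p^j$. We claim that, for a suitable sign, the value $s=\mp m$ gives an obstructed resonance at both $z=0$ and $z=\infty$. The condition on the $\mu_i$ is clear from (\ref{eq:table}). If $a\ne1$, there is no common eigenline, so $C'\ne0$ for either sign.

If $a=1$, then $\tau=0$, so $\Pi\Pi'=0$ or $\Pi'\Pi=0$. If both held, $\Phi_0$ would interchange the eigenlines of $\Pi$ and have trace zero. Suppose that $\Pi'\Pi=0$. Then
\[\Pi\Pi'(1-\Pi)=(1-\Pi')\Pi\Pi'=\Pi\Pi'\ne0,\]
which says that $C'\neq0$ at both points for $s=-m$. In the other case $s=m$ works. This proves the claim.

The column $F^0e_0$ provides the formal solution that Proposition \ref{prop:hill} requires at $z=0$. Apply that proposition with $I$ an interval of radii in the interior of $P_-$. Let $r$ be an interior point of $I$, and define $r'$ by $r=|q|r'^p$. For $Y$ in the resulting plane put $Z=\Psi\varphi(Y)$. Frobenius is horizontal, $\Psi^{\pm1}$ are bounded, and $\varphi$ carries $|\cdot|_r$ to $|\cdot|_{r'}$. So at radius $r'$ we have
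\[(\theta+A)Z=O(r^m|Z|_{r'}).\]

The degrees that occur in $Y$ are bounded by a constant times $m$. So the norms of $Z$ at the radii near $r'$ differ by a factor at most exponential in $m$. It follows that truncating $Z$ at degree $p^{l'}m$, for a large fixed $l'$, changes it by at most $r^m|Z|_{r'}$. The truncations therefore form a plane on which the truncated operator is $O(r^m)$.

By (\ref{eq:radii}) we have $r<|q|/r=r'^{-p}$. So for large $j$ this operator has norm less than $|pm|^2r'^{-pm}$ on that plane. This contradicts Lemma \ref{lem:schur}(c) for $y=1/z$, at radius $1/r'$ and with $pm$ in place of $m$.

\smallskip\noindent\emph{Step 3. The case $0<a<1$.}
Since $\tau\ne0,1$, all entries of $\Phi$ are units in $E[[s]]$. After a diagonal change of basis, $\Phi=\Phi(u(s))$ for formal series $u(s)$, and $W(u(0))\cong\dcris(V_0)$. By Proposition \ref{prop:form}, the model of the twisted family agrees modulo every power of $s$ with the model built in Theorem \ref{thm:exist}. Undoing the twist gives
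\begin{equation}\label{eq:formal}
V_{\kappa s}\cong\cV_{s,u(s)}\quad\text{over }E[[s]].
\end{equation}
The functions $\tr V_{\kappa s}(g)-\tr\cV_{s,u}(g)$, for $g\in G_{\Q_p}$, generate a finitely generated ideal in the affinoid algebra of a polydisc. By (F3) we may replace $u(s)$ by a convergent solution. This is alternative (b).

\smallskip\noindent\emph{Step 4. The case $a=0$.}
Now $\tau=1$, so $\Phi$ is triangular. A common eigenline of $\Pi$ and $\Phi$ spans a subbundle of $\cN$, modulo every power of $s$, that is stable under $\nabla$ and Frobenius. It is $\Gamma_1$-stable by Proposition \ref{prop:form}(c). Rank one modules over Artinian rings come from characters \cite[Proposition 2.3.1]{bch}. Undoing the twist, we obtain a formal map $\cR(\delta)\to D(V)$ that is nonzero modulo $\epsilon$. The residue at $z=1$ shows that $\delta|_{\Z_p^\times}$ is $1$ or $\langle\chi\rangle^{-\epsilon}$.

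Keep this restriction and regard $\delta(p)$ as a new variable. By \cite[\S4.4]{kpx}, the cohomology of $D(V)(\delta^{-1})$ is locally computed, compatibly with base change, by a complex $C^0\to C^1\to C^2$ of finite free modules. The maximal minors of $C^0\to C^1$ vanish along our formal curve, since this map has a kernel vector there that is nonzero modulo $\epsilon$. By (F3) they vanish along a convergent curve. This gives the characters $\delta_\epsilon$.

At a crystalline fibre, either $\delta_\epsilon(p)$ or $p^\epsilon\delta_\epsilon(p)$ is an eigenvalue of Frobenius, according to $\delta|_{\Z_p^\times}$. The valuations of the two eigenvalues add up to $h+\epsilon$, so one of them is independent of $\epsilon$. For large $\epsilon$ it is the slope. This is alternative (a).\qed

\section{Families of eigenforms}

We deduce the main theorems. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$, and let $\rho_f:G\to\mathrm{GL}_2(E)$ be the cohomologically normalized representation of $f$. It is odd and absolutely irreducible, with prime-to-$p$ conductor $N$. At $p$ it is crystalline with weights $0$ and $h=k_0-1$, and Frobenius has characteristic polynomial $X^2-a_p(f)X+\psi(p)p^h$. By purity, the ratio of the roots is not $p^{\pm1}$, and $H^2(G_{\Q_\ell},\ad\rho_f)=0$ for every prime $\ell$.

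We use two global theorems.
\begin{enumerate}[(G1)]
\item We have $H^1_f(\Q,\ad\rho_f)=0$ unless $f$ has complex multiplication by a subfield of $\Q(\mu_{p^\infty})$ \cite[\S5]{nt}. The exception cannot arise when $p\nmid N$.
\item For $p\ge5$, a continuous, odd, irreducible, finitely ramified two-dimensional $p$-adic representation of $G_\Q$ that is de Rham at $p$ with distinct weights comes from a cuspidal eigenform, up to twist. This is due to Pan \cite{pan}, completing work of Skinner--Wiles, Kisin, Emerton, and Hu--Tan.
\end{enumerate}
We also use the rigid space of two-dimensional pseudocharacters of $G$ \cite{chen}. Near $\tr\rho_f$, the universal pseudocharacter is the trace of a representation.

\begin{proof}[Proof of Main Theorem \ref{main1}]
Enlarge $E$ to contain $u$, and put $u^\circ=(a_p(f)-u,u)$. Then $\Phi(u^\circ)$ has the same characteristic polynomial as the crystalline Frobenius. The Hodge line of $\dcris(\rho_f)$ is not stable under Frobenius, since otherwise $\rho_f$ would split at $p$.

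The line $L(u^\circ)$ is not stable either. To see this, suppose that it is spanned by $w$ with $\Phi w=\alpha w$, and let $\alpha'$ be the other eigenvalue. Reducing the equation $B_1w=-aw$ modulo $w$ gives $(p\alpha'/\alpha-1)\Pi w\equiv0$. As $\Pi$ and $B_1$ have no common eigenline, $\alpha=p\alpha'$, which is impossible.

Both lines are thus spanned by cyclic vectors, so $W(u^\circ)\cong\dcris(\rho_f)$. Theorem \ref{thm:exist} now gives a family $\cV$ deforming $\rho_f|_{G_{\Q_p}}$.

Let $\fR_G$ and $\fR_p$ be the universal deformation rings of $\rho_f$ and $\rho_f|_{G_{\Q_p}}$ on Artinian $E$-algebras. The local representation has only scalar endomorphisms and is unobstructed, so $\fR_p$ is smooth of dimension $5$. The global Euler characteristic formula gives $\dim\fR_G\ge3$. Therefore
\[\fR=\fR_G\,\widehat\otimes_{\fR_p}E[[s,u_0-u_0^\circ,u_1-u_1^\circ]]\]
has dimension at least $1$.

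A tangent vector of $\fR/(s)$ gives a global class that is crystalline at $p$, by Theorem \ref{thm:exist}(a). At the other primes $H^1_f=H^1$, because $H^2$ vanishes. So the class is zero by (G1). The trace and determinant of $\Phi$ are then constant to first order. Since $u_0^\circ\ne u_1^\circ$, the tangent vector is zero. We conclude that
\begin{equation}\label{eq:ring}
\fR=E[[s]].
\end{equation}

Apply (F3) to the equations that equate $\tr\cV$ with the restriction of the universal pseudocharacter. We obtain an analytic family $\rho_s$ through $\rho_f$ and an analytic function $u(s)$ with $\tr\rho_s|_{G_{\Q_p}}=\tr\cV_{s,u(s)}$. After shrinking, every $\rho_s$ is odd and absolutely irreducible.

We may also assume that every $\rho_s$ has prime-to-$p$ conductor $N$. Indeed, at $\ell\mid N$ the Weil--Deligne representations form a family with constant action of inertia \cite[\S7.8]{bch}. If the monodromy operator is nonzero at $s=0$, it is nonzero nearby. If it is zero at $s=0$, the vanishing of $H^2$ shows that the Weil representation admits no nonzero monodromy operator there, and this is an open condition.

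Let $m$ be positive and sufficiently divisible. By Theorem \ref{thm:exist}, the fibre $\cV_{m,u(m)}$ is crystalline with weights $0$ and $h+\kappa m$, and its slope is given by (\ref{eq:slope}). This slope is positive, so the fibre is irreducible, and hence isomorphic to $\rho_m|_{G_{\Q_p}}$. By (G2) and local-global compatibility, $\rho_m$ belongs to a newform of weight $k_0+\kappa m$ and level $N$. The traces of Frobenius elements under $\rho_s$ are the required analytic functions.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main2}]
Consider the compact ring of power series bounded by $1$ on the open disc around $k_0$ with the radius of the given disc. Evaluation at the weights of the family embeds it as a closed subring of a product of copies of $\cO_E$. By the Chebotarev density theorem, the traces of the $\rho_{f_k}$ define a continuous pseudocharacter with values in this ring. On a smaller disc it is the trace of a family of representations. The Sen weights of this family are $0$ and $k-1$, because this holds at infinitely many points.

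Theorem \ref{thm:class} applies with $\epsilon=k-k_0$. Its alternative (a) gives (a). In its alternative (b), the number $u_1(0)$ is a root of (\ref{eq:quad}), and Theorem \ref{thm:exist}(c) gives (\ref{eq:slope}) after restriction.

Finally, suppose that we are in case (b) and that (\ref{eq:quad}) is separable. The line $L(u(0))$ is not stable under Frobenius, so $\rho_f$ is not split at $p$, and (\ref{eq:ring}) applies. By (\ref{eq:formal}), our family gives an $E[[s]]$-algebra map $\fR\to E[[s]]$ for one of the two roots. Each root admits only one such map. So there are at most two possibilities for the collection of Taylor series at $k_0$ of the functions $a_\ell$, and hence at most two families.
\end{proof}

\begin{thebibliography}{99}

\bibitem{artin} M.~Artin. On the solutions of analytic equations. \emph{Invent. Math.} 5, 1968.

\bibitem{bch} J.~Bella\"iche and G.~Chenevier. Families of Galois representations and Selmer groups. \emph{Ast\'erisque} 324, 2009.

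\bibitem{bell} R.~Bellovin. $p$-adic Hodge theory in rigid analytic families. \emph{Algebra Number Theory} 9, 2015.

\bibitem{ber02} L.~Berger. Repr\'esentations $p$-adiques et \'equations diff\'erentielles. \emph{Invent. Math.} 148, 2002.

\bibitem{ber08} L.~Berger. \'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es. \emph{Ast\'erisque} 319, 2008.

\bibitem{berdih} L.~Berger. A $p$-adic family of dihedral $(\varphi,\Gamma)$-modules. arXiv:0903.2183.

\bibitem{bc} L.~Berger and P.~Colmez. Familles de repr\'esentations de de Rham et monodromie $p$-adique. \emph{Ast\'erisque} 319, 2008.

\bibitem{bhs} C.~Breuil, E.~Hellmann, and B.~Schraen. A local model for the trianguline variety and applications. \emph{Publ. Math. IH\'ES} 130, 2019.

\bibitem{ce} F.~Calegari and M.~Emerton. The Hecke algebra $\mathbf T_k$ has large index. \emph{Math. Res. Lett.} 11, 2004.

\bibitem{chen} G.~Chenevier. The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings. In \emph{Automorphic forms and Galois representations}, vol.~1. Cambridge, 2014.

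\bibitem{cc} F.~Cherbonnier and P.~Colmez. Repr\'esentations $p$-adiques surconvergentes. \emph{Invent. Math.} 133, 1998.

\bibitem{coleman} R.~Coleman. $p$-adic Banach spaces and families of modular forms. \emph{Invent. Math.} 127, 1997.

\bibitem{cs} R.~Coleman and W.~Stein. Approximation of eigenforms of infinite slope by eigenforms of finite slope. In \emph{Geometric aspects of Dwork theory}. de Gruyter, 2004.

\bibitem{conti} A.~Conti. $p$-adic rigidity of eigenforms of infinite slope. arXiv:2403.16918.

\bibitem{dwork} B.~Dwork. \emph{Lectures on $p$-adic differential equations}. Springer, 1982.

\bibitem{gouvea} F.~Gouv\^ea. Where the slopes are. \emph{J. Ramanujan Math. Soc.} 16, 2001.

\bibitem{hida} H.~Hida. Galois representations into $\mathrm{GL}_2(\Z_p[[X]])$ attached to ordinary cusp forms. \emph{Invent. Math.} 85, 1986.

\bibitem{kl} K.~Kedlaya and R.~Liu. On families of $(\varphi,\Gamma)$-modules. \emph{Algebra Number Theory} 4, 2010.

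\bibitem{kpx} K.~Kedlaya, J.~Pottharst, and L.~Xiao. Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules. \emph{J. Amer. Math. Soc.} 27, 2014.

\bibitem{kisin} M.~Kisin. Overconvergent modular forms and the Fontaine--Mazur conjecture. \emph{Invent. Math.} 153, 2003.

\bibitem{ltxz} R.~Liu, N.~X.~Truong, L.~Xiao, and B.~Zhao. Slopes of modular forms and geometry of eigencurves. arXiv:2302.07697.

\bibitem{mw} W.~Magnus and S.~Winkler. \emph{Hill's equation}. Interscience, 1966.

\bibitem{nt} J.~Newton and J.~Thorne. Adjoint Selmer groups of automorphic Galois representations of unitary type. \emph{J. Eur. Math. Soc.} 25, 2023.

\bibitem{pan} L.~Pan. The Fontaine--Mazur conjecture in the residually reducible case. \emph{J. Amer. Math. Soc.} 35, 2022.

\bibitem{shah} S.~Shah. Interpolating Hodge--Tate and de Rham periods. \emph{Res. Math. Sci.} 5, 2018.

\end{thebibliography}

\end{document}
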